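\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ve}{V_{\mathrm{eff}}}
\newcommand{\Ob}{\overline O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\title{The lifetime of solitary waves in a slowly varying potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider nonlinear Schr\"odinger equations with a bounded potential varying on the length scale $1/h$. Fr\"ohlich, Gustafson, Jonsson and Sigal showed that a solution starting $\ep_0$-close to a solitary wave remains a solitary wave obeying Newton's law for times of order $(h+\ep_0^2)^{-1}$.

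We extend the time to $(h^3+h\ep_0+\ep_0^2)^{-1}$, with an $L^2$ error $O(\ep_0+h^2)$. This holds in dimensions $d\le3$ under spectral conditions that allow internal modes, and unconditionally for $|\psi|^{2s}\psi$, $1\le s<2$, on the line. The resulting time $h^{-3}$ is optimal in our class of $C^5$ potentials.
\end{abstract}

\section{Introduction}

This paper concerns the length of time for which a solitary wave of
\begin{equation}\label{nls}
i\partial_t\psi=(-\Delta+V)\psi-f(\psi),\qquad \psi(0)=\psi_0\in H^1(\R^d),
\end{equation}
moves like a point particle. The model nonlinearity is $f(\psi)=|\psi|^{2s}\psi$ with $s<2/d$. For $V=0$ the solitary waves are the functions $\cS_{av\gamma}\eta_\mu$, where
\begin{equation}\label{sol}
\cS_{av\gamma}u(x)=e^{i(\frac12v\cdot(x-a)+\gamma)}u(x-a),\qquad (-\Delta+\mu)\eta_\mu=f(\eta_\mu),\quad\eta_\mu>0 .
\end{equation}
Slow variation of the real potential $V$ is expressed by
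\begin{equation}\tag{$V_k$}
V\in C^k,\qquad |\partial^\alpha V|\le C_0h^{|\alpha|}\quad\text{for }|\alpha|\le k .
\end{equation}
Suppose that
\begin{equation}\label{data}
\|\psi_0-\cS_{a_0v_0\gamma_0}\eta_{\mu_0}\|_{H^1}\le\ep_0,\qquad |v_0|\le C_0,\quad \mu_0\in I_0,
\end{equation}
where $I_0\subset(0,\infty)$ is a compact interval. Put
\[
\ep_*=\ep_0+h,\qquad \delta_*=\ep_0+h^2,\qquad \Ve(a)=\|\eta_\mu\|_{L^2}^{-2}\int V(a+x)\eta_\mu(x)^2\,dx .
\]
Fr\"ohlich, Gustafson, Jonsson and Sigal \cite{FGJS}, who write $\ep_V$ for $h$, treated times $t\le c(h+\ep_0^2)^{-1}$ under $(V_2)$. They proved that $\psi$ is a solitary wave up to $O(\ep_*)$ in $H^1$, and that its parameters satisfy Newton's equations up to $O(\ep_*^2)$. This covers a bounded number of oscillations in a well of $V$. We state our result first for power nonlinearities on the line.

\begin{theorem}\label{t1}
Let $d=1$ and $f(\psi)=|\psi|^{2s}\psi$ with $1\le s<2$. There are $c,C>0$, depending only on $s,I_0,C_0$, with the following property. If $(V_5)$ and \eqref{data} hold and $\ep_*\le c$, then for
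\begin{equation}\label{time}
0\le t\le c\,(\ep_*\delta_*)^{-1}
\end{equation}
we have $\psi=\cS_{av\gamma}(\eta_\mu+w)$. Here $\mu$ is constant, $|\mu-\mu_0|+|a(0)-a_0|+|v(0)-v_0|\le C\ep_0$, and
\begin{gather}
\|w\|_{L^2}\le C\delta_*,\qquad \|w\|_{H^1}\le C\delta_*\min\{1+ht,\ (1+\ep_*t)^{1/2}\},\label{wb}\\
\dot a=v+O(\delta_*^2),\qquad \tfrac12\dot v=-\nabla\Ve(a)+O(\delta_*^2),\qquad \dot\gamma=\mu-V(a)+\tfrac14v^2+O(\ep_*^2).\label{ode}
\end{gather}
If $s=1$, all this holds for $t\le c\,(h\ep_*^2)^{-1}$, and $\|w\|_{H^1}\le C\delta_*(1+ht)^{1/2}$.
\end{theorem}

Note that $\nabla\Ve=\nabla V+O(h^3)$. So for $\ep_0\le h^2$, and in particular for an exact solitary wave, every conclusion of \cite{FGJS} holds up to time $ch^{-3}$ instead of $ch^{-1}$, and the $L^2$ error stays $O(h^2)$. Theorem~\ref{t3} gives the same for general nonlinearities in dimensions $d\le3$.

The next theorem shows that the time $h^{-3}$ cannot be improved under $(V_5)$. It also shows that the time $h^{-1}$ of \cite{FGJS} cannot be improved under $(V_2)$, so some additional smoothness is necessary.

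\begin{theorem}\label{t2}
Let $d=1$, $f(\psi)=|\psi|^{2s}\psi$ with $1.97\le s<2$, and $(k,n)=(5,2)$ or $(2,1)$. There are $\omega\in(0,1]$ and $v_0,C>0$ such that the following holds for every $M\ge1$ and all sufficiently small $h$. For $V=h^k\cos\omega x$, which satisfies $(V_k)$, and $\psi_0=\cS_{0v_00}\eta_1$, the $L^2$ distance of $\psi(t)$ from the set of all solitary waves is at least $Mh^n$ at some time $t\le CMh^{n-k}$.
\end{theorem}

We do not know whether $h^{-3}$ is optimal for $V(x)=V_1(hx)$ with one fixed smooth $V_1$.

The particle limit goes back to Fr\"ohlich, Tsai and Yau \cite{FTY} and Bronski and Jerrard \cite{BJ}. After \cite{FGJS}, Abou Salem \cite{AS} reached times $\theta h^{-1}\log(1/h)$. On such intervals Holmer and Zworski \cite{HZ} obtained the error $h^{2-C\theta}$ for the cubic equation on the line. Datchev and Ventura \cite{DV} extended this to more general data and to the Hartree equation. These two papers also compare $(a,v)$ with an exact Newtonian orbit, whereas we follow \cite{FGJS} in asserting differential equations with errors. Jonsson, Fr\"ohlich, Gustafson and Sigal \cite{JFGS} reached times up to $h^{-3/2}$ for slow waves near the bottom of a convex trap. Bambusi and Maspero \cite{BM} reached all polynomial times in a different regime, that of a small multiple of a fixed Schwartz potential. In our setting the radiation may be trapped and hit the wave again and again.

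The Lyapunov functional of \cite{FGJS} is the energy of $w$ in the moving frame. The potential changes it at the relative rate $h$, because it accelerates distant radiation. We count Bogoliubov quasi-particles instead, since acceleration does not change their number. Two further facts control the nonlinear change of this number. First, radiation passes the wave only a bounded number of times during a time $1/h$. Second, if internal quanta are given the weight $\frac12$, the conversion of two of them into one quantum of radiation (the damping process of \cite{BP}) leaves the count unchanged. The latter is a relation of Manley--Rowe type.

Several tools are borrowed. The first term of our correction to the profile is that of \cite{HZ}. The artificial damping of the discrete spectrum is as in Beceanu \cite{Be}. The large-scale virial estimate is modelled on \cite{KMM}, and its combination with smoothing estimates on \cite{CM}. For $s=1$ we track the Lax eigenvalue \cite{ZS}, as in the formal perturbation theory of \cite{KN}.

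Section~\ref{s2} contains the general theorem. Section~\ref{s3} introduces the quasi-particle number and Section~\ref{s4} the equations in the moving frame. Sections~\ref{s5} and~\ref{s6} establish approximate conservation laws, from which Section~\ref{s7} derives the main result. Sections~\ref{s8} and~\ref{s9} treat the cubic equation and optimality. Two linear results are proved in the appendices.

\emph{Notation.} We identify $\mathbb C$ with $\R^2$ and multiplication by $-i$ with the matrix $J$. The real $L^2$ product and norm are $\ip\cdot\cdot$ and $\|\cdot\|$. In spectral arguments we complexify $\R^2$, write $i$ for the new imaginary unit, and extend $\ip\cdot\cdot$ bilinearly. The space $H^k_n$ has norm $\|\langle x\rangle^nu\|_{H^k}$, and $L^2_n=H^0_n$. A function is \emph{localized} if it lies in every $H^2_n$. We write $F=\Ob(b)$ if the integral of the norm of $F$ over every time interval of length at most $1$ is $O(b)$.

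\section{Main result}\label{s2}

Let $d\le3$, and let $I\subset(0,\infty)$ be a compact interval with $I_0$ in its interior. Write $\eta=\eta_\mu$, $L=-\Delta+\mu-f'(\eta)$ and $A=JL$. We assume the following, uniformly for $\mu\in I$.
\begin{itemize}
\item[(A)] (Nonlinearity) $f(z)=g(|z|^2)z$ with $g$ real, and $f\in C^2(\R^2)\cap C^3(\R^2\setminus0)$. For some $2<p_0\le3$ and $2\le p<1+4/d$,
\[
|D^kf(z)|\lesssim|z|^{p_0-k}\quad(0<|z|\le1,\ k\le3),\qquad |Df(z)|\lesssim|z|^{p-1}\quad(|z|\ge1).
\]
\item[(B)] (Solitary waves) $\mu\mapsto\eta_\mu\in H^2$ is a $C^1$ family of positive radial solutions of \eqref{sol}.
\item[(C)] (Stability) $\partial_\mu\|\eta_\mu\|^2>0$, and $L$ has exactly one negative eigenvalue, which is simple.
\item[(D)] (Null space) $\ker L=\operatorname{span}\{J\eta,\partial_1\eta,\dots,\partial_d\eta\}$.
\item[(E)] (Internal modes) There is $\kappa_0>0$ such that any eigenvalues $i\lambda,i\lambda',i\lambda''\in i(0,\mu)$ of $A$, not necessarily distinct, satisfy
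\[
\lambda\le\big(1-\tfrac19(3-p_0)^2\big)\mu-\kappa_0,\qquad |\lambda+\lambda'-\lambda''|\ge\kappa_0 .
\]
\item[(F)] (Limiting absorption) Let $P_c$ be the spectral projection of $A$ for $\pm i[\mu,\infty)$. For some $\sigma\ge4$, the operators $(z-A)^{-1}P_c:L^2_\sigma\to L^2_{-\sigma}$ are bounded uniformly in $\operatorname{Re}z>0$.
\end{itemize}

Condition (A) gives global well-posedness in $H^1$, with conservation of mass and energy. It admits saturable nonlinearities and all powers $\frac12<s<\frac2d$, but not the Hartree nonlinearities allowed in \cite{FGJS}. Conditions (B)--(D) are the usual hypotheses for orbital stability.

Conditions (E) and (F) do not appear in \cite{FGJS}. For $p_0=3$, (E) only says that internal modes stay away from the threshold and are not in three-wave resonance with each other. No Fermi golden rule is assumed. Condition (F) is the standard consequence of the absence of embedded eigenvalues and of threshold eigenvalues and resonances; see \cite{KS,EG,ES} for $d=1,2,3$. We verify (E) and (F) for $d=1$, $1<s<2$ in Appendix~\ref{aB}. For $d=2,3$ they remain hypotheses.

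\begin{theorem}\label{t3}
Assume (A)--(F). There are $c,C>0$ such that, if $(V_5)$ and \eqref{data} hold and $\ep_*\le c$, then the decomposition of Theorem~\ref{t1} and the estimates \eqref{wb}, \eqref{ode} hold on the interval \eqref{time}.
\end{theorem}

The proof is completed in Section~\ref{s7}.

\section{Zero modes, internal modes, and the quasi-particle number}\label{s3}

Put $\zeta=\partial_\mu\eta$, $m=\frac12\|\eta\|^2$, $m'=\ip\zeta\eta>0$, and
\[
\cT=\operatorname{span}\{\partial_j\eta,\ Jx_j\eta,\ J\eta,\ \zeta\},\qquad X=(J\cT)^\perp\subset L^2 .
\]
We use the following consequences of (B)--(D); see \cite{We} and \cite[Section 4, Appendix D]{FGJS}. We have $L\zeta=-\eta$ and $LJx_j\eta=-2J\partial_j\eta$. The splitting $L^2=\cT\oplus X$ is invariant under $A$, and $\ip{Lq}q\gtrsim\|q\|_{H^1}^2$ on $X\cap H^1$. Let $\Pi$ be the projection onto $X$ along $\cT$.

It follows that $A$ is invertible on $X$, and skew-adjoint on $X\cap H^1$ for the product $\ip{L\,\cdot}\cdot$. Its essential spectrum is $\pm i[\mu,\infty)$, with spectral projections $P_\pm$. Each $q\in X$ decomposes as
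\[
q=q_d+q_c,\qquad q_d=\sum_jz_j\phi_j,\qquad q_c=q_++q_-,\qquad q_\pm=P_\pm q,
\]
where the sum is finite, $A\phi_j=i\nu_j\phi_j$ and $0<|\nu_j|<\mu$.

We also use the standard decay estimates. The functions in $\cT$ decay at every exponential rate below $\sqrt\mu$, and $A^{-1}\Pi$ preserves such decay. The function $\phi_j$ decays at every rate below $\sqrt{\mu-|\nu_j|}$. Finally $\eta\gtrsim e^{-\theta|x|}$ for every $\theta>\sqrt\mu$.

Define a real operator $\Gamma$, equal to zero on $\cT$, and the \emph{quasi-particle number} $Q$ by
\begin{equation}\label{Gam}
\Gamma q=iq_+-iq_-+\frac i2\sum_j(\sgn\nu_j)z_j\phi_j,\qquad Q(q)=\tfrac12\ip{\Gamma q}{Jq}\qquad(q\in X).
\end{equation}

\begin{lemma}\label{l1}
Let $n\in\R$.
\begin{itemize}
\item[(a)] $P_\pm$ is bounded on $L^2_n$, and $\Gamma_1:=\Gamma-J$ is bounded from $L^2_{-n}$ to $H^{7/4}_n$.
\item[(b)] Let $\pm\operatorname{Im}z$ range over a compact subset of $(-\infty,\mu)$. Then $(z-A)^{-1}P_\pm$, with the inverse taken on $\operatorname{Ran}P_\pm$, has norm $O(\langle z\rangle^{-1})$ on $L^2_n$ and $O(\langle z\rangle^{-1/2})$ from $H^{-1}_n$ to $L^2_n$.
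\item[(c)] The form $\ip{\Gamma q}{Jq'}$ is symmetric and depends only on $\Pi q,\Pi q'$. Moreover $\ip{\Gamma q}{JAq}=0$ on $H^1$, and $Q(q)\asymp\|q\|^2$ on $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $A=A_0+U$ with $A_0=J(-\Delta+\mu)$, so that $U$ decays exponentially. Put $G=(z-A)^{-1}$ and $G_0=(z-A_0)^{-1}$. Let $\mathcal C$ be the line $\operatorname{Im}z=\mu'$, where $0<\mu'<\mu$ exceeds all $\nu_j$. On $\mathcal C$, and for $|\operatorname{Re}z|\ge1$ with $\operatorname{Im}z$ bounded, the Fourier multiplier $G_0$ satisfies
\[
\|G_0\|_{L^2_n\to H^\theta_n}\lesssim\langle z\rangle^{\theta/2-1}\quad(0\le\theta\le2),\qquad \|G_0\|_{H^{-1}_n\to L^2_n}\lesssim\langle z\rangle^{-1/2}.
\]
For these $z$, $G$ is uniformly bounded on $L^2$; for large $z$ use a Neumann series. Hence $G=G_0+G_0UG_0+G_0UGUG_0$ satisfies the same bounds.

The spectral theorem gives $P_+=\frac12+\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{\mathcal C}G\,dz$ on $H^1$, and likewise for the projection $P_+^0$ of $A_0$. Thus
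\[
P_+-P^0_+=\frac1{2\pi i}\int_{\mathcal C}G_0UG\,dz ,
\]
and the integrand is $O(\langle z\rangle^{-9/8})$ from $L^2_{-n}$ to $H^{7/4}_n$. The same holds for $P_-$, and $i(P^0_+-P^0_-)=J$. This proves (a), and (b) for $|\operatorname{Re}z|\ge1$. For the remaining $z$, take $\mu'>\operatorname{Im}z$ and use
\[
(z-A)^{-1}P_+=\frac1{2\pi i}\int_{\mathcal C}(z-z')^{-1}(z'-A)^{-1}dz' .
\]

For (c), note that $\Gamma q\in X=(J\cT)^\perp$. On $X\cap H^1$ we have $\Gamma=A\chi(A)$ with $\chi$ bounded and positive. So $\ip{\Gamma q}{Jq'}=\ip{L\chi(A)q}{q'}$ is symmetric and nonnegative, and it vanishes for $q'=Aq$. By (a) it is bounded on $L^2$, so the Cauchy--Schwarz inequality gives $\|\Gamma q\|^2\lesssim Q(q)$. Finally $\Gamma^2q=-q_c-\frac14q_d$, whence $\|q\|\lesssim\|\Gamma q\|$ on $X$.
\end{proof}

\section{The moving frame and the corrected profile}\label{s4}

We fix $\mu$ by $\|\eta_\mu\|=\|\psi_0\|$. By (C), $|\mu-\mu_0|\lesssim\ep_0$. Suppose $\psi$ is at a small $L^2$ distance $r$ from $\{\cS_{av\gamma}\eta\}$. As in \cite[Section 5]{FGJS}, the implicit function theorem gives unique parameters ($\gamma$ modulo $2\pi$), which are $C^1$ in $t$, such that
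\begin{equation}\label{orth}
\psi=\cS_{av\gamma}(\eta+w),\qquad \|w\|\lesssim r,\qquad \ip w{x\eta}=\ip w{J\nabla\eta}=0,\quad \ip w{J\zeta}=0 .
\end{equation}
Indeed, the Jacobian at $\eta$ is diagonal, and its entries are nonzero multiples of $m$ and $m'$. Conservation of mass gives $2\ip\eta w=-\|w\|^2$. Hence
\[
w=\Pi w+\beta\zeta,\qquad\beta=-\|w\|^2/(2m').
\]

Let $\cE'(u)=(-\Delta+\mu)u-f(u)$ and $N(w)=f(\eta+w)-f(\eta)-f'(\eta)w$. Substituting \eqref{orth} in \eqref{nls} shows that $u=\eta+w$ solves $\dot u=J\cE'(u)+\cM u$, that is,
\begin{equation}\label{weq}
\dot w=Aw+\cM(\eta+w)-JN(w).
\end{equation}
Here $\cM=JR+\cK$, with
\begin{gather*}
R=V(a+x)-V(a)-\nabla V(a)\cdot x,\qquad \cK=\alpha_1\cdot\nabla+J(\alpha_2\cdot x+\alpha_3),\\
\alpha_1=\dot a-v,\qquad\alpha_2=\tfrac12\dot v+\nabla V(a),\qquad \alpha_3=\dot\gamma-\mu+V(a)+\tfrac14v^2-\tfrac12v\cdot\dot a .
\end{gather*}
The evolution generated by $A_0+\cM$ is conjugate, through $\cS_{av\gamma}$, to $e^{-it(-\Delta+V)}$. It is therefore unitary, and it obeys the Strichartz estimates on unit time intervals because $V$ is bounded.

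From now on $\delta$ is a small number with $\delta\ge h^2$, and $\ep=h+\delta$. Thus $\ep^2\lesssim\delta$ and $h^3+\delta^2\le\ep\delta$. We work on an interval $[0,T]$ on which
\begin{equation}\label{boot}
\|w\|\le\delta,\qquad\|\nabla w\|\le\delta^{(d-1)/4},\qquad|v|\le C_1 .
\end{equation}
Constants are independent of $h$, $\delta$ and $T$.

\begin{lemma}\label{l2}
Assume $(V_2)$. Then $\alpha=O(\ep^2)$ and
\begin{equation}\label{al}
|\alpha_1|+|\tfrac12\dot v+\nabla\Ve(a)|+|m'\alpha_3+\ip{R\eta}\zeta|\lesssim\delta^2 .
\end{equation}
Moreover $N(w)=\Ob(\delta^2)$ in $L^2$, and $\|w\|_{L^r}^r=\Ob(\delta^r)$ for $2\le r\le2+4/d$.
\end{lemma}

\begin{proof}
Put $Y=\cM w-JN(w)$. Pairing \eqref{weq} with the vectors in \eqref{orth} gives
\begin{equation}\label{mod}
\begin{gathered}
m\alpha_1=\ip Y{x\eta},\qquad m(\tfrac12\dot v+\nabla\Ve(a))=\ip Y{J\nabla\eta},\\
m'\alpha_3+\ip{R\eta}\zeta=-\tfrac12\|w\|^2-\ip Y{J\zeta}.
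\end{gathered}
\end{equation}
We have $|N(w)|\lesssim|w|^2+|w|^p$. With $\theta=d(p-2)/2$, the Gagliardo--Nirenberg inequality and \eqref{boot} give $\|w\|_{L^p}^p\lesssim\|w\|^{p-\theta}\|\nabla w\|^\theta\lesssim\delta^2$. Since $|R|\lesssim h^2|x|^2$, the right sides in \eqref{mod} are $O(\delta^2+|\alpha|\delta)$. This yields first $\alpha=O(\ep^2)$ and then \eqref{al}.

Next, $\dot w-(A_0+\cM)w=\cM\eta+O(|w|+|w|^p)$, and $\|\cM\eta\|\lesssim\delta$. On a unit interval the Strichartz norms control $L^r_tL^{2r}_x$ for $1\le r\le p$. So their supremum $\mathsf s$ satisfies $\mathsf s\lesssim\delta+\mathsf s^p$, and $\mathsf s\lesssim\delta$ by continuity. This gives the last two claims.
\end{proof}

The gradient of $w$ is controlled by the mechanical energy $E=\frac14v^2+\Ve(a)$. Let $\bar E$ be the same expression with $v$ replaced by $\bar v=v+m^{-1}\ip{J\nabla w}w$.

\begin{lemma}\label{l3}
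Assume $(V_2)$. Then $|E-\bar E|\lesssim\delta\|\nabla w\|$, and
\begin{align}
\|\nabla w(t)\|^2&\lesssim\|\nabla w(0)\|^2+\delta^2+|E(t)-E(0)|,\label{grad}\\
|\partial_t\bar E|&\lesssim\|\nabla V\|_\infty\,\delta\,(\delta+\|\nabla w\|)+\|\nabla^2V\|_\infty\,\delta .\label{mom}
\end{align}
\end{lemma}

\begin{proof}
The first claim is clear. By \eqref{orth}, the conserved energy of $\psi$ plus $\mu m$ equals
\[
\cE(\eta+w)+mE+\tfrac12v\cdot\ip{J\nabla w}w+\ip{V(a+\cdot)\eta}w+\tfrac12\ip{V(a+\cdot)w}w .
\]
The last two terms are $O(\delta^2)$, since $\ip{V(a+\cdot)\eta}w=V(a)\ip\eta w+\ip{R\eta}w$. Also $\cE(\eta+w)-\cE(\eta)=\frac12\|\nabla w\|^2+O(\delta^2+\|w\|_{L^{p+1}}^{p+1})$, and $\|w\|_{L^{p+1}}^{p+1}\lesssim\delta^{p-1}\|w\|_{H^1}^2$. This proves \eqref{grad}.

The momentum $\ip{J\nabla\psi}\psi$ equals $m\bar v$. By Ehrenfest's theorem \cite[Appendix A]{FGJS}, its derivative is
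\[
-\int\nabla V|\psi|^2=-2m\nabla\Ve(a)+O(\|\nabla V\|_\infty\delta^2+\|\nabla^2V\|_\infty\delta).
\]
Since $\dot a-\bar v=O(\delta^2+\delta\|\nabla w\|)$, \eqref{mom} follows.
\end{proof}

Now assume $(V_5)$. Let $R_j$ be the term of degree $j$ in the Taylor expansion of $R$ at $x=0$, and put
\[
c_2=-\ip{R_2\eta}\zeta/m',\qquad \hat R=R_2+c_2,\qquad N_2(w)=\tfrac12f''(\eta)(w,w),\qquad N_3=N-N_2 .
\]
By \eqref{al} and $\nabla\Ve=\nabla V+O(h^3)$,
\begin{equation}\label{Mapp}
\cM=J\hat R+O(\ep\delta)\quad\text{as an operator from }H^k_{n+3}\text{ to }H^{k-1}_n\qquad(k=0,1).
\end{equation}

\begin{proposition}\label{p1}
There is a localized $\xi=\xi_2+\xi_3+\xi_4\in X$, with $\xi_j=O(h^j)$ and with $\xi_2$ even in $x$ and linear in $\nabla^2V(a)$, such that $q=\Pi w-\xi$ satisfies
\begin{equation}\label{qeq}
\dot q=Aq+\Pi\cM q-\Pi J\big[f''(\eta)(\xi_2,q)+N_2(q)+N_3(w)\big]+O(\ep\delta^2),
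\end{equation}
with the error measured in $L^2$. In particular, again with the error in $L^2$,
\begin{equation}\label{rough}
\|q\|\lesssim\delta,\qquad\dot q=(A+\cM)q+\Ob(\delta^2).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathsf D=v\cdot\nabla_a-2\nabla V(a)\cdot\nabla_v$, and define $\xi_j(a,v)\in X$ by
\begin{gather*}
A\xi_2=-\Pi JR_2\eta,\qquad A\xi_3=\mathsf D\xi_2-\Pi JR_3\eta,\\
A\xi_4=\mathsf D\xi_3-\Pi J\big[R_4\eta+\hat R\xi_2-N_2(\xi_2)\big].
\end{gather*}
Each $\xi_j$ is a sum of fixed localized functions, multiplied by monomials in $v$ and in derivatives of $V$ at $a$ of total order $j$. So $\mathsf D\xi_4=O(h^5)$, and $\dot\xi-\mathsf D\xi=\alpha_1\cdot\nabla_a\xi+2\alpha_2\cdot\nabla_v\xi=O(h^3\ep\delta)$. Therefore
\begin{equation}\label{Z}
Z:=JR\eta+A\xi-\dot\xi+J\hat R\xi_2-JN_2(\xi_2)\qquad\text{satisfies}\qquad\Pi Z=O(h^2\ep\delta).
\end{equation}
Apply $\Pi$ to \eqref{weq}, using $\cK\eta\in\cT$ and $w=q+\xi+\beta\zeta$. In $L^2$ we have
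\[
\cM(\xi+\beta\zeta)=J\hat R\xi_2+O(\ep\delta^2),\qquad N_2(w)=N_2(\xi_2+q)+O(\ep\delta^2).
\]
Together with \eqref{Z} this gives \eqref{qeq}. For \eqref{rough}, note that $(1-\Pi)\cM q=O(\ep^2\delta)$ and that the bracket in \eqref{qeq} equals $N(w)+O(\delta^2)$.
\end{proof}

\section{Local decay and averaging}\label{s5}

In this section we assume only $(V_2)$, and $q\in C([0,T];X\cap H^1)$ is any function satisfying \eqref{rough}. Since $\cM=O(\ep^2)$ from $L^2$ to $H^{-1}_{-2}$,
\begin{equation}\label{weak}
\dot q=Aq+\Ob(\delta^2)\quad\text{in }H^{-1}_{-2}.
\end{equation}
A \emph{window} is a subinterval of $[0,T]$ of length at most $1/\ep$. Put $\rho=\langle x\rangle^{-\sigma}$.

\begin{proposition}\label{p2}
On every window, $\int\|\rho q_c\|^2dt\lesssim\delta^2$ and $\int\|\rho q_c\|_{L^3}^3dt\lesssim\delta^3$.
\end{proposition}

We derive this from the following lemma, which is proved in Appendix~\ref{aA}. Let $\tilde A=AP_c-(1-P_c)=A_0+\tilde U$. The operator $\tilde U$ maps $L^2_{-n}$ to $L^2_n$ for all $n$.

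\begin{lemma}\label{l4}
Let $W(t,x)$ be real, continuous, and $C^2$ in $x$, with
\[
|\nabla W|\lesssim\ep,\qquad|W(t,0)|+|\nabla W(t,0)|+|\nabla^2W|\lesssim\ep^2 .
\]
Let $u\in C([0,\tau];H^1)$, $\tau\le1/\ep$, solve $\dot u=(\tilde A+JW)u+F$. If $\ep$ is small, then
\[
\|\rho u\|_{L^2_{t,x}}+\|\rho u\|_{L^3_{t,x}}\lesssim\mathsf M:=\|u\|_{L^\infty_tL^2_x}+\|F\|_{L^1_tL^2_x}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p2}]
By \eqref{weak}, the localized function $q_d$ satisfies \eqref{rough}. Hence so does $q_c$, and $Aq_c=\tilde Aq_c$. Let $\theta(t)=\int^t\alpha_1$, integrated from the start of the window, so that $\theta=O(\delta)$. Put $u(t,x)=q_c(t,x-\theta)$ and $W(t,x)=(R+\alpha_2\cdot x+\alpha_3)|_{x-\theta}$. Conjugation by this translation changes $\tilde U$ by $O(\delta)$ in operator norm. So Lemma~\ref{l4} applies with $F=\Ob(\delta^2)$, and $\mathsf M\lesssim\delta+\delta^2/\ep\lesssim\delta$.
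\end{proof}

We say that a scalar function $b(t)$ has \emph{amplitude} $b_0$ and \emph{frequency} $\nu$ if $|b|\lesssim b_0$ and $\dot b=i\nu b+\Ob(\ep b_0)$. In a product, amplitudes multiply and frequencies add. By \eqref{weak}, $z_j$ has amplitude $\delta$ and frequency $\nu_j$. The components of $v$ have amplitude $1$ and frequency $0$. Under $(V_5)$, the entries of $\nabla^2V(a)$ have amplitude $\delta$ and frequency $0$.

\begin{lemma}\label{l5}
Let $b$ have amplitude $b_0$ and frequency $\nu$, and let $\phi\in L^2_2$ be fixed. On every window,
\[
\int b\,dt=O(b_0)\quad\text{if }\nu\ne0,\qquad\quad\int b\,\ip\phi{q_\pm}\,dt=O(b_0\delta)\quad\text{if }\pm\nu>-\mu .
\]
\end{lemma}

\begin{proof}
The integrands are the derivatives of $b/(i\nu)$ and $b\ip\phi{(A+i\nu)^{-1}P_\pm q}$, up to errors $\Ob(\ep b_0)$ and $\Ob(\ep b_0\delta)$. In the second case this uses \eqref{weak} and Lemma~\ref{l1}(b).
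\end{proof}

\section{Approximate conservation laws}\label{s6}

\begin{proposition}\label{p3}
Assume (A)--(F) and $(V_5)$, and let $q$ be as in Proposition~\ref{p1}. For $t\le T$,
\begin{equation}\label{cons}
|Q(q(t))-Q(q(0))|\lesssim\delta^3(1+\ep t),\qquad|E(t)-E(0)|\lesssim\delta^2(1+\ep t).
\end{equation}
\end{proposition}

The Taylor remainder $N_3$ is handled by the following lemma, proved at the end of the section.

\begin{lemma}\label{l6}
On every window, $\int|\ip{\Gamma q}{N_3(w)}|\,dt\lesssim\delta^3$. Also $\ip{N_3(w)}{\nabla\eta}=\Ob(\delta^3)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p3}]
It suffices to bound the increments over one window. Let $B=\hat R-f''(\eta)(\xi_2,\cdot)$. This is multiplication by a symmetric matrix that depends linearly on $\nabla^2V(a)$.

\emph{The number.} We have $\partial_tQ=\ip{\Gamma q}{J\dot q}$. Here the term $\ip{Jq}{J\cM q}$ is read as zero, which is justified by the unitarity of the evolution generated by $A_0+\cM$. The term $\ip{\Gamma_1q}{J\cM q}$ is evaluated by \eqref{Mapp} and Lemma~\ref{l1}(a). With \eqref{qeq} and Lemma~\ref{l1}(c) we get
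\begin{equation}\label{dQ}
\partial_tQ=-\ip{\Gamma q}{Bq-N_2(q)}+\ip{\Gamma q}{N_3(w)}+O(\ep\delta^3).
\end{equation}
The first pairing converges because $Jq\cdot\hat Rq=0$ pointwise. Insert $q=\sum z_j\phi_j+q_++q_-$ in it.

Since $\Gamma_1$ and $f''(\eta)$ decay rapidly, the terms with at least two factors $q_c$ add up to
\[
O\big(\delta\|\rho q_c\|^2+\|\rho q_c\|_{L^3}^3\big).
\]
By Proposition~\ref{p2} their integral is $O(\delta^3)$.

For the other terms, observe that $\ip{\Gamma q}{Bq-N_2(q)}$ is the derivative of $\frac12\ip q{Bq}-\frac13\ip q{N_2(q)}$ in the direction $\Gamma q$, because $f$ is a gradient. By \eqref{Gam}, this derivative multiplies each monomial by $i$ times its total charge, where $q_\pm$ has charge $\pm1$ and $z_j$ has charge $\frac12\sgn\nu_j$. There are four types of monomials.
\begin{itemize}
\item $\partial^2V(a)\,z_jz_k$. If $\nu_j,\nu_k$ have opposite signs, the charge is zero. Otherwise $\nu_j+\nu_k\ne0$.
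\item $z_jz_kz_l$. Here $\nu_j+\nu_k+\nu_l\ne0$ by (E).
\item $\partial^2V(a)\,z_j\ip\phi{q_\pm}$. Here $\pm\nu_j>-\mu$.
\item $z_jz_k\ip\phi{q_\pm}$. If both $\nu_j$ and $\nu_k$ have the sign $\mp$, the charge is $\pm1\mp\frac12\mp\frac12=0$. Otherwise $\pm(\nu_j+\nu_k)>-\mu$.
\end{itemize}
Thus every such monomial is either absent or has integral $O(\delta^3)$ by Lemma~\ref{l5}. With Lemma~\ref{l6} this proves the first estimate.

\emph{The energy.} We have $\dot E=v\cdot(\frac12\dot v+\nabla\Ve)+\alpha_1\cdot\nabla\Ve$. Use \eqref{mod}, \eqref{Mapp}, Lemma~\ref{l6} and $w=\xi_2+q+O(\ep\delta)$. The terms without $q$ vanish because $\hat R$ and $\xi_2$ are even. Hence
\[
m\dot E=\ip{Bq-N_2(q)}{v\cdot\nabla\eta}+\Ob(\ep\delta^2).
\]
The terms $Bq$ and $f''(\eta)(q_d,q_c)$ contribute $O(\delta^2)$ by Lemma~\ref{l5}, and so does $N_2(q_c)$ by Proposition~\ref{p2}. Finally $[\partial_j,L]=-f''(\eta)(\partial_j\eta,\cdot)$, so by \eqref{weak}
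\[
\ip{N_2(q_d)}{\partial_j\eta}=\ip{\partial_jq_d}{Lq_d}=\tfrac12\partial_t\ip{J\partial_jq_d}{q_d}+\Ob(\delta^3).
\]
We multiply by $v_j$ and integrate by parts. Since $\dot v=O(\ep)$, the result is $O(\delta^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l6}]
Let $\Upsilon=|w|^6$ if $d=1$, and $\Upsilon=0$ otherwise. By Lemma~\ref{l2}, $\int\Upsilon\,dx=\Ob(\delta^6)$. We claim that, pointwise,
\begin{equation}\label{N3}
|N_3|\lesssim\min\{\eta^{p_0-3}|w|^3,\ |w|^2+|w|^3\}+\Upsilon,\qquad|Jw\cdot N_3|\lesssim\eta^{p_0-2}|w|^3+\Upsilon .
\end{equation}
For $|w|\le\eta/2$ this is Taylor's formula. For $|w|>\eta/2$ we estimate the four terms of $N_3$ separately, using $Jw\cdot f(\eta+w)=-J\eta\cdot f(\eta+w)$ and the fact that $p>3$ occurs only for $d=1$. Since $|\nabla\eta|\lesssim\eta^{3-p_0}$, the second claim of the lemma follows.

By Lemma~\ref{l1}(a) and $H^{7/4}\subset L^\infty$, we have $|\Gamma q-Jw|\lesssim\delta\rho^3$. By (E) and the decay estimates of Section~\ref{s3},
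\[
|w-q_c|\lesssim\delta\min\{\rho^3,\eta^{(3-p_0)/3}\}.
\]
Where $|q_c|\ge|w-q_c|$, \eqref{N3} gives $|\Gamma q\cdot N_3|\lesssim\rho^3(|q_c|^3+\delta|q_c|^2)+\Upsilon$. Elsewhere it gives $|N_3|\lesssim\delta^3$, and so $|\Gamma q\cdot N_3|\lesssim\delta^4\rho^3$. Now integrate, using Proposition~\ref{p2} and $\delta\le\ep$.
\end{proof}

\section{Proof of the main result}\label{s7}

Let $\delta=M\delta_*$, with $M\ge1$ to be chosen, and let $C_1^2=(C_0+1)^2+8C_0+2$. At $t=0$ we have $\|w\|_{H^1}+|a-a_0|+|v-v_0|\lesssim\ep_0$. Let $T\le c_1(\ep\delta)^{-1}$ be maximal such that \eqref{boot} holds on $[0,T]$. Lemma~\ref{l1}(c), \eqref{cons} and \eqref{grad} give, with $C$ independent of $M$,
\[
\|w\|^2\le C\delta_*^2+C\delta^2(\delta+c_1),\qquad\|\nabla w\|^2+|E(t)-E(0)|\le C\delta^2(1+\ep t)\le C\delta(\delta+c_1).
\]
Also $v^2\le v(0)^2+8C_0+4|E(t)-E(0)|$. Choose $M$ large, then $c_1$ small, then $\ep_*$ small. All inequalities in \eqref{boot} are then strict, so $T=c_1(\ep\delta)^{-1}$.

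Lemma~\ref{l2} gives \eqref{ode}, and it only remains to show $\|\nabla w\|\lesssim\delta(1+ht)$. If $\delta\le h$, this follows from the bound above. If $\delta\ge h$, put $D=\delta+\sup_{[0,t]}\|\nabla w\|$. Lemma~\ref{l3} gives $D^2\lesssim\delta D(1+ht)$, as required. This proves Theorem~\ref{t3}. By Appendix~\ref{aB}, it also proves Theorem~\ref{t1} for $1<s<2$. \qed

\section{The cubic equation}\label{s8}

Let $d=1$ and $s=1$. Condition (F) fails because of a threshold resonance, but Sections~\ref{s3} and~\ref{s4} and \eqref{weak} do not use it. By Appendix~\ref{aB}, $A$ has no eigenvalues on $X$. We replace Proposition~\ref{p3} by the following.

\begin{proposition}\label{p4}
For $t\le T$,
\[
|Q(q(t))-Q(q(0))|\lesssim\delta^3+h^2\ep\delta^2t,\qquad|E(t)-E(0)|\lesssim\delta^2(1+ht).
\]
\end{proposition}

For $t\le c_1(h\ep^2)^{-1}$ we have $h^2\ep t\le c_1$ and $\delta^2ht\le c_1$. Since for $d=1$ \eqref{boot} only asks for $\|\partial_xw\|\le1$, the argument of Section~\ref{s7} then proves Theorem~\ref{t1} for $s=1$.

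\begin{proof}
\emph{Step 1: two invariants.} We use these facts from \cite{ZS}. The spectrum of
\[
i\begin{pmatrix}\partial_x&-u/\sqrt2\\-\bar u/\sqrt2&-\partial_x\end{pmatrix}
\]
is preserved by \eqref{nls} with $V=0$. It is shifted by $-v/4$ under $\cS_{av\gamma}$, and reflected in the imaginary axis under $x\mapsto-x$. For $u=\eta_\mu$ it contains the isolated, algebraically simple eigenvalue $\mathsf z=\frac i2\sqrt\mu$, whose eigenfunction decays exponentially.

Multiplication by $u\in L^2$ is bounded from $H^1_n$ to $L^2_n$. By analytic perturbation theory, $\mathsf z(u)$ and its eigenfunction in $H^1_n$ (with $n$ large and fixed) are real analytic on an $L^2$ ball about $\eta$. The gradient of $\mathsf z$ is quadratic in the eigenfunction, so it is analytic with values in $H^1_n$. Put
\[
\Phi(u)=\tfrac12\|u\|^2-4\operatorname{Im}\mathsf z(u),\qquad\mathsf v(u)=-4\operatorname{Re}\mathsf z(u).
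\]
On solitary waves, $\Phi=0$ and $\mathsf v=v$. The gradients $\Phi'(u)$ and $\mathsf v'(u)$ are orthogonal to $J\cE'(u)$. Linearizing this at $\eta$ shows that $\Phi'(\eta)$ and $\mathsf v'(\eta)$ vanish on $X$, since $A$ is invertible there. Their values on $\cT$ are known. Hence $\Phi'=0$ at every solitary wave, and $\mathsf v'(\eta)=\frac2mJ\partial_x\eta$.

The symmetric operator $\Phi''(\eta)+J\Gamma$ is compact and vanishes on $\cT$. Its quadratic form is invariant under $e^{tA}$. Since $A$ has no eigenvalues on $X$, the RAGE theorem shows that this form has time average zero on $X\cap H^1$. Hence $\Phi''(\eta)=-J\Gamma$. For $\tilde u=\eta+w-\xi=\eta+q+\beta\zeta$ we conclude that
\begin{equation}\label{Phi}
\Phi(\tilde u)=Q(q)+O(\delta^3),\qquad\Phi'(\tilde u)=-J\Gamma q+O_{H^1_n}(\delta^2).
\end{equation}

\emph{Step 2: the number.} By \eqref{weq}, \eqref{Mapp} and $\|w\|_{L^4}^2=\Ob(\delta^2)$,
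\begin{align*}
\partial_t\tilde u={}&J\cE'(\tilde u)+(\cK-c_2J)\tilde u\\
&+J(R+c_2)q-Jf''(\eta)(\xi_2,q)+(Z+c_2J\eta)+\Ob_{L^2}(h^2\ep\delta).
\end{align*}
The first line does not change $\Phi$. Since $J\hat R\eta\in X$, we have $(1-\Pi)(Z+c_2J\eta)=O(h^3)$. So \eqref{Z}, \eqref{Phi} and Lemma~\ref{l1} give
\[
\partial_t\Phi(\tilde u)=-\ip q{\mathsf Cq}+\Ob(h^2\ep\delta^2),\qquad\mathsf C=\tfrac12(B\Gamma+\Gamma^*B).
\]
Since $\hat RJ+J^*\hat R=0$, the operator $\mathsf C$ is $O(h^2)$ from $L^2_{-n}$ to $L^2_n$. By \eqref{Gam}, $\ip{q_+}{\mathsf Cq_-}=0$. Define
\[
\mathsf G(q,q')=\sum_\pm\frac{\mp1}{2\pi i}\int_\R\big\langle(z-A)^{-1}P_\pm q,\ \mathsf C(-z-A)^{-1}P_\pm q'\big\rangle\,dz .
\]
By Lemma~\ref{l1}(b), this symmetric form is $O(h^2)$ on $H^{-1}_{-2}\times L^2$, and it is linear in $V''(a)$. From $\mathrm{p.v.}\!\int_\R(z-A)^{-1}P_\pm\,dz=\pm i\pi P_\pm$ we get $\mathsf G(Aq,q)+\mathsf G(q,Aq)=\ip q{\mathsf Cq}$. So \eqref{weak} gives $\partial_t[\Phi(\tilde u)+\mathsf G(q,q)]=\Ob(h^2\ep\delta^2)$, which proves the first estimate.

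\emph{Step 3: the energy.} Let $v^\sharp=v+\mathsf v(u)$, where $u=\eta+w$. By \eqref{orth}, $v^\sharp=v+O(\delta^2)$. Since $\ip{\mathsf v'(u)}{\cK u}=-2\alpha_2$,
\[
\dot v^\sharp=-2V'(a)+\ip{\mathsf v'(u)}{JRu}=-2\Ve'(a)+V''(a)\ip\phi w+O(h\delta^2),
\]
where $\phi\in L^2_2$ is fixed, and odd by the reflection symmetry. As $\xi_2$ is even, we may replace $w$ by $q$. Therefore
\[
\partial_t\big[\tfrac14(v^\sharp)^2+\Ve(a)\big]=\tfrac12vV''(a)\ip\phi q+O(h\delta^2)=\partial_t\big[\tfrac12vV''(a)\ip\phi{A^{-1}q}\big]+\Ob(h\delta^2),
\]
by \eqref{weak}. This proves the second estimate.
\end{proof}

\section{Optimality of the time scale}\label{s9}

We prove Theorem~\ref{t2}. Let $\mu=1$. By Appendix~\ref{aB} the only internal frequencies are $\pm\lambda$, and $\lambda^2\le s^3(2-s)<\frac14$. Let $A\phi=i\lambda\phi$, and let $z(\cdot)$ be the corresponding coordinate. It is a nonzero multiple of $\ip{J\bar\phi}\cdot$ and vanishes on $\cT$.

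The number $z(Je^{i\omega x}\eta)$ is a nonzero multiple of $\int e^{i\omega x}\eta\bar\phi_1$, where $\phi_1$ is the first component of $\phi$. Since $A$ is off-diagonal, $\phi_1\ne0$. By analyticity we can choose $\omega\in(0,1]$ so that $c_+\neq0$, where $c_\pm=\frac12z(Je^{\pm i\omega x}\eta)$. Put $v_0=\lambda/\omega$.

Take $V=\kappa\cos\omega x$, and let $\delta\to0$ with
\[
\kappa\le\delta^2,\qquad\delta^3/\kappa\to0 .
\]
We claim that $\|w\|$ reaches $\delta$ by the time $T=C_*\delta/\kappa$, if $C_*$ is a large constant. Suppose not.

The potential satisfies $(V_2)$ with $h$ replaced by $\delta$, so we may use Lemmas~\ref{l2} and~\ref{l3} and Section~\ref{s5} with $\ep=2\delta$. As long as \eqref{boot} holds, \eqref{mom} gives $\partial_t\bar E=O(\kappa\delta)$, so $\bar E$ changes by $O(\delta^2)$. Then \eqref{grad} gives $\|\partial_xw\|\lesssim\delta$, and hence $v=v_0+O(\delta^2)$. Thus \eqref{boot} holds on $[0,T]$, and
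\[
\omega a(t)=\lambda t+O(\delta^2T)=\lambda t+o(1).
\]

The function $q=\Pi w$ satisfies \eqref{rough}, because $R\eta=O(\delta^2)$. By \eqref{weq}, $z=z(w)$ satisfies
\[
\dot z=i\lambda z+\kappa\big(c_+e^{i\omega a}+c_-e^{-i\omega a}\big)-z(JN_2(q))+\Ob(\delta^3),\qquad z(0)=0 .
\]
Multiply by $e^{-i\lambda t}$ and integrate. In $e^{-i\lambda t}z(JN_2(q))$, the terms without $q_c$ have frequency $\lambda$, $-\lambda$ or $-3\lambda$. The coefficients of the terms linear in $q_c$ have frequency $0$ or $-2\lambda$, and $2\lambda<\mu$. By Lemma~\ref{l5} and Proposition~\ref{p2}, each window contributes $O(\delta^2)$. Hence
\[
|z(T)|\ge\kappa T(|c_+|-o(1))-O(\delta^2+\delta^3T)=C_*\delta\,(|c_+|-o(1)).
\]
For large $C_*$ this contradicts $|z|\le C\|w\|$, and the claim follows.

By conservation of mass and \eqref{orth}, $\|w\|$ is at most a constant $C_2\ge1$ times the distance of $\psi$ from the set of all solitary waves. The choice $\kappa=h^k$, $\delta=C_2Mh^n$ proves the theorem. \qed

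\appendix
\section{Proof of the local decay estimate}\label{aA}

We prove Lemma~\ref{l4}. Put $\ell=\ep^{-1/2}$ and $Y=\|\rho u\|_{L^2_{t,x}}$. Call an operator \emph{admissible} if it is bounded from $L^2_tL^2_\sigma$ to $L^2_tL^2_{-\sigma}$, uniformly in $\ep$. By (F) and Plancherel's theorem, the Duhamel operator $\mathcal G$ of $\tilde A$ is admissible.

Suppose that the Duhamel operator of $\tilde A+JW_1$ is admissible, where $W_1$ is real. Then the solution of $-\dot y=(\tilde A+JW_1)^*y+\varphi$, $y(\tau)=0$, satisfies
\begin{equation}\label{dual}
\|\rho y\|_{L^2_{t,x}}+\|y\|_{L^\infty_tL^2_x}\lesssim1\qquad\text{whenever }\|\varphi\|_{L^2_tL^2_\sigma}\le1 .
\end{equation}
The first bound follows by duality, and the second from $\frac12\|y(t)\|^2\le\int|\ip{\tilde U^*y+\varphi}y|$.

\medskip\noindent\textbf{Dimensions two and three.} We may assume $\tau\le c/\ep$ with $c$ small. Convolve $W$ with an even mollifier of width $\ell$. This changes $W$ by $O(\ep)$, which we absorb in $F$. The rescaled potential $\ell^2W(\ell^2t,\ell x)$ is then bounded on $|x|\le1$, and each of its $x$-derivatives of order at least two is bounded, uniformly in $\ep$.

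For such potentials Fujiwara \cite{Fu} proved the following. For $0<r=t-t'\le c$, the Schr\"odinger propagator has the kernel $(4\pi ir)^{-d/2}\mathsf a\,e^{i\Sigma}$, where $\Sigma$ is the classical action and $|\mathsf a-1|\lesssim r$. The constants depend only on the bounds just listed. The classical path stays within $O(1+|x|+|x'|)$ of the origin, so $\Sigma=|x-x'|^2/(4r)+O(r(1+|x|^2+|x'|^2))$.

Return to the original variables. The kernel for $A_0+JW$ is $O(r^{-d/2})$, so the Strichartz estimates hold on $[0,\tau]$. It differs from the kernel for $A_0$ by $O(\ep r^{1-d/2}\langle x\rangle^2\langle x'\rangle^2)$. Let $\mathcal G_W$ and $\mathcal G_0$ be the two Duhamel operators. By Schur's test, $\mathcal D=\mathcal G_W-\mathcal G_0$ is admissible with norm $O(\sqrt c)$.

A solution of $\dot u_1=(\tilde A+JW)u_1+\varphi$ with zero data satisfies $u_1=(\mathcal G_0+\mathcal D)(\tilde Uu_1+\varphi)$. Equivalently,
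\[
u_1=\mathcal G\varphi+(1+\mathcal G\tilde U)\mathcal D(\tilde Uu_1+\varphi).
\]
For small $c$, the map $\varphi\mapsto u_1$ is therefore admissible. Now \eqref{dual} with $W_1=W$ gives
\[
\Big|\int\ip u\varphi\Big|=\Big|\ip{u(0)}{y(0)}+\int\ip Fy\Big|\lesssim\mathsf M,
\]
that is, $Y\lesssim\mathsf M$.

Let $p_1=2+4/d>3$. The Strichartz estimates bound $u-\mathcal G_W\tilde Uu$ by $C\mathsf M$ in $L^{p_1}_{t,x}$. Let $\varphi_n$ be the restriction of $\tilde Uu$ to $t\in[n,n+1]$. On $[n',n'+1]$, the $L^{p_1}_{t,x}$ norm of $\rho\,\mathcal G_W\varphi_n$ is at most $C\langle n'-n\rangle^{-1}\|\varphi_n\|_{L^2_tL^2_\sigma}$. For $n'\le n+1$ this is a Strichartz estimate, and otherwise it follows from the kernel bound. Convolution with $\langle n\rangle^{-1}$ maps square summable sequences to $p_1$-summable ones. So $\|\rho u\|_{L^{p_1}_{t,x}}\lesssim\mathsf M$, and interpolation gives the $L^3$ bound.

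\medskip\noindent\textbf{Dimension one.} \emph{Step 1: a virial estimate.} Let $\Lambda=(1-\partial_x^2)^{1/4}$ and $u_1=\Lambda^{-1}u$. For $r\in\{1,\ell\}$ put
\[
b_r(x)=\int_0^{x/r}\rho^2,\qquad\mathcal B=\Lambda^{-1}J(b_r\partial_x+\partial_xb_r)\Lambda^{-1}.
\]
The operator $\mathcal B$ is symmetric and bounded on $L^2$. Since $\langle x\rangle^{-1}b_r=O(1/r)$ in $C^1$, we have $|\ip{\tilde Uu}{\mathcal Bu}|\lesssim r^{-1}\|\rho u\|^2$. The convolution kernel $\mathsf k$ of $\Lambda^{-1}$ satisfies $\mathsf k,x\mathsf k'\in L^1$. So $[W,\Lambda^{-1}]=O(\ep)$ from $L^2$ to $H^1$, and $[W,\mathcal B]=O(\ep)$ on $L^2$. Hence
\[
\partial_t\ip u{\mathcal Bu}=\int\big(4b_r'|\partial_xu_1|^2-b_r'''|u_1|^2\big)dx+O\big(\ep\|u\|^2+r^{-1}\|\rho u\|^2+\|F\|\|u\|\big).
\]
The linear growth of $W$ is harmless here: apply the identity to $u$ times a cutoff and let the cutoff tend to $1$. We integrate in time, using $|b_1'''|\lesssim\rho^2$ and $|b_\ell'''|\lesssim\ep$:
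\begin{equation}\label{vir}
\|\rho u\|_{L^2_tH^{1/2}_x}\lesssim\mathsf M+Y,\qquad\big\|\sqrt{b_\ell'}\,\partial_xu_1\big\|_{L^2_{t,x}}\lesssim\mathsf M+\ell^{-1/2}Y .
\end{equation}

\emph{Step 2: the dual solution.} Let $y$ be as in \eqref{dual} with $W_1=0$, continued to $t<0$ with $\varphi=0$. We claim that
\begin{equation}\label{sup}
\sup_x\big(\|y(\cdot,x)\|_{L^2_t}+\|\partial_xy(\cdot,x)\|_{L^2_t}\big)\lesssim1 .
\end{equation}
In complex notation, $y$ solves a free Schr\"odinger equation with the source $\Psi=\tilde U^*y+\varphi$, which is bounded in $L^2_tL^2_\sigma$. Up to a constant of modulus one, its Fourier--Laplace transform in $t$ is
\[
\hat y(x)=\frac1{2k}\int e^{ik|x-x'|}\hat\Psi(x')\,dx',\qquad\operatorname{Im}k\ge0 .
\]
Therefore $|\partial_x\hat y|\le\int|\hat\Psi|$ and $|\hat y(x)-e^{ik|x|}\hat y(0)|\le\int|x'||\hat\Psi|$. Also $|\hat y(0)|\lesssim\|\rho\hat y\|+\|\partial_x\hat y\|_\infty$. Plancherel's theorem gives \eqref{sup}.

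\emph{Step 3: conclusion.} Let $\chi$ be a smooth cutoff at scale $\ell$, equal to $1$ for $|x|\le\ell$ and to $0$ for $|x|\ge2\ell$. The operators $\chi W$, $\chi''$ and $[\chi,\tilde U]$ are $O(\ep)$ on $L^2$. So
\[
\partial_t(\chi u)=\tilde A\chi u+2J\chi'\partial_xu+F_1,\qquad\|F_1\|_{L^1_tL^2_x}\lesssim\mathsf M .
\]
Pairing with $y$ gives
\[
\Big|\int\ip{\chi u}\varphi\Big|\lesssim\mathsf M+\big\|\sqrt{b_\ell'}\,\partial_xu_1\big\|_{L^2_{t,x}}\big\|(b_\ell')^{-1/2}\Lambda(\chi'y)\big\|_{L^2_{t,x}} .
\]
Here $(b_\ell')^{-1/2}=\ell^{1/2}\langle x/\ell\rangle^\sigma$, and $\Lambda:H^1\to L^2$ is bounded with the weight $\langle x/\ell\rangle^\sigma$, uniformly in $\ell$. So the last factor is at most $C\ell^{1/2}\|\chi'y\|_{L^2_tH^1_x}\lesssim1$, by \eqref{sup}. Moreover $\|\rho(1-\chi)u\|_{L^2_{t,x}}\le\ell^{1-\sigma}\mathsf M$. With \eqref{vir} we obtain $Y\lesssim\mathsf M+\ell^{-1/2}Y$, and hence $Y\lesssim\mathsf M$. Finally $\|\rho u\|_{L^3}^3\le\|u\|\,\|\rho u\|_{L^4}^2$ and $H^{1/2}\subset L^4$, so \eqref{vir} gives the $L^3$ bound. \qed

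\section{The spectral conditions for powers on the line}\label{aB}

Let $d=1$ and $f(\psi)=|\psi|^{2s}\psi$ with $1\le s<2$. Condition (A) holds with $p_0=3$, and (B)--(D) are classical \cite{We}. By scaling we take $\mu=1$. The next statement is an application of the factorization of Chang, Gustafson, Nakanishi and Tsai \cite{CGNT}; for closely related results see also \cite{CM2}.

\begin{proposition}
If $s=1$, then $A$ has no nonzero eigenvalue. If $1<s<2$, its only nonzero eigenvalues are a simple pair $\pm i\lambda$ with $\lambda<1$ and $\lambda^2\le s^3(2-s)$, and (E), (F) hold.
\end{proposition}

\begin{proof}
Let $\mathsf c=\sech^2sx$ and $S=\partial_x+\tanh sx$. Then $L=\operatorname{diag}(L_0,L_1)$, where $L_1=S^*S$ and $L_0=L_1-2s(s+1)\mathsf c$. Put
\[
L_2=SS^*=1-\partial_x^2+(s-1)\mathsf c,\qquad L_3=1-\partial_x^2-(s-1)(2s-1)\mathsf c .
\]
The identity $SL_0S^*=S^*L_3S$ of \cite{CGNT} gives $S^2L_0L_1=L_2L_3S^2$.

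Suppose that $Au=i\lambda u$ with $u=(u_1,u_2)\neq0$ and $\lambda\ne0$. Then $y=S^2u_2$ solves $L_2L_3y=\lambda^2y$. Also $y\ne0$, because $L_0L_1$ vanishes on $\ker S^2=\operatorname{span}\{\eta,x\eta\}$. Conversely, an eigenfunction $y$ of $L_2L_3$ with eigenvalue $\lambda^2\neq0$ gives the eigenfunction $(S^*)^2L_3y$ of $L_1L_0$, and hence one of $A$. For $s=1$ the operator $L_2L_3$ has constant coefficients, which proves the first claim.

Let $s>1$. The ground state of $L_3$ is $y_0=\mathsf c^{(s-1)/(2s)}$, with eigenvalue $s(2-s)>0$. The operator $L_2L_3$ is self-adjoint and positive for the product $\ip{L_2^{-1}\cdot}\cdot$, with essential spectrum $[1,\infty)$. Its eigenvalues below $1$ are counted by the negative directions of the form $\mathfrak t(y)=\ip{(L_3-L_2^{-1})y}y$ on $H^1$.

The operator $-\partial_x^2-2s^2\mathsf c$ annihilates $\tanh sx$, so it is nonnegative on functions vanishing at $0$. Since $(s-1)(2s-1)<2s^2$ and $L_2\ge1$,
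\begin{equation}\label{dir}
\mathfrak t(y)\gtrsim\|y'\|^2\qquad\text{if }y(0)=0 .
\end{equation}
On the other hand $L_2^{-1}\ge2-L_2$, so $\mathfrak t(y)\le2\int(y'^2-(s-1)^2\mathsf c\,y^2)$. This is negative for some $y=\varphi\in C_c^\infty$, and $\varphi(0)\ne0$ by \eqref{dir}. So there is exactly one eigenvalue $\lambda^2<1$, and (E) holds. With $y_0$ normalized, we have $\ip{L_2^{-1}y_0}{y_0}^{-1}\le\ip{L_2y_0}{y_0}\le s^2$. Hence $\lambda^2\le s^3(2-s)$.

Suppose that $Au=\pm iu$ has a bounded solution $u\neq0$. Then $L_3y=L_2^{-1}y$ has a bounded real solution $y\ne0$. Let $y_n=\chi_ny$, where $\chi_n$ is a cutoff at scale $n$. The kernel $G$ of $L_2^{-1}$ satisfies $0\le G\le e^{-|x-x'|}$, so
\[
\mathfrak t(y_n)=\int\chi_n'^2y^2+\frac12\iint G(x,x')\big(\chi_n(x)-\chi_n(x')\big)^2y(x)y(x')\longrightarrow0 .
\]
Also $\mathfrak t(y_n,\varphi)\to0$. Choose $\theta$ with $y(0)+\theta\varphi(0)=0$. By \eqref{dir},
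\[
\|(y_n+\theta\varphi)'\|^2\lesssim\mathfrak t(y_n+\theta\varphi)\longrightarrow\theta^2\mathfrak t(\varphi).
\]
This forces $\theta=0$, $y(0)=0$ and $y'=0$, a contradiction. So $\pm i$ are neither eigenvalues nor resonances.

For every power on the line, $A$ has no eigenvalue $i\lambda$ with $|\lambda|>1$; see \cite[Theorem 1.1]{Kim} and \cite{CGP}. In the absence of such eigenvalues and of threshold resonances, Krieger and Schlag's estimates \cite[Sections 6 and 8]{KS} give
\[
\|e^{tA}P_c\|_{L^2_\sigma\to L^2_{-\sigma}}\lesssim\langle t\rangle^{-3/2}\qquad(\sigma>3/2);
\]
see \cite[Proposition 2.3]{CM} for this form. Taking the Laplace transform gives (F).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} W.~K. Abou Salem. Solitary wave dynamics in time-dependent potentials. \emph{J. Math. Phys.} 49, 2008.
\bibitem{BM} D.~Bambusi and A.~Maspero. Freezing of energy of a soliton in an external potential. \emph{Comm. Math. Phys.} 344, 2016.
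\bibitem{Be} M.~Beceanu. New estimates for a time-dependent Schr\"odinger equation. \emph{Duke Math. J.} 159, 2011.
\bibitem{BJ} J.~C. Bronski and R.~L. Jerrard. Soliton dynamics in a potential. \emph{Math. Res. Lett.} 7, 2000.
\bibitem{BP} V.~S. Buslaev and G.~S. Perel'man. On the stability of solitary waves for nonlinear Schr\"odinger equations. \emph{Amer. Math. Soc. Transl. Ser. 2} 164, 1995.
\bibitem{CGNT} S.-M. Chang, S.~Gustafson, K.~Nakanishi and T.-P. Tsai. Spectra of linearized operators for NLS solitary waves. \emph{SIAM J. Math. Anal.} 39, 2007.
\bibitem{CGP} C.~Collot, P.~Germain and E.~Pacherie. Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states. \emph{Proc. Amer. Math. Soc.}, 2026.
\bibitem{CM} S.~Cuccagna and M.~Maeda. On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule. arXiv:2405.11763.
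\bibitem{CM2} S.~Cuccagna and M.~Maeda. On the asymptotic stability on the line of ground states of the pure power NLS with $0\le2-p\ll1$. arXiv:2410.01546.
\bibitem{DV} K.~Datchev and I.~Ventura. Solitary waves for the Hartree equation with a slowly varying potential. \emph{Pacific J. Math.} 248, 2010.
\bibitem{EG} M.~B. Erdo\u gan and W.~R. Green. Dispersive estimates for matrix Schr\"odinger operators in dimension two. \emph{Discrete Contin. Dyn. Syst.} 33, 2013.
\bibitem{ES} M.~B. Erdo\u gan and W.~Schlag. Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II. \emph{J. Anal. Math.} 99, 2006.
\bibitem{FGJS} J.~Fr\"ohlich, S.~Gustafson, B.~L.~G. Jonsson and I.~M. Sigal. Solitary wave dynamics in an external potential. \emph{Comm. Math. Phys.} 250, 2004. arXiv:math-ph/0309053.
\bibitem{FTY} J.~Fr\"ohlich, T.-P. Tsai and H.-T. Yau. On the point-particle (Newtonian) limit of the non-linear Hartree equation. \emph{Comm. Math. Phys.} 225, 2002.
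\bibitem{Fu} D.~Fujiwara. A construction of the fundamental solution for the Schr\"odinger equation. \emph{J. Anal. Math.} 35, 1979; and Remarks on convergence of the Feynman path integrals. \emph{Duke Math. J.} 47, 1980.
\bibitem{HZ} J.~Holmer and M.~Zworski. Soliton interaction with slowly varying potentials. \emph{Int. Math. Res. Not.}, 2008.
\bibitem{JFGS} B.~L.~G. Jonsson, J.~Fr\"ohlich, S.~Gustafson and I.~M. Sigal. Long time motion of NLS solitary waves in a confining potential. \emph{Ann. Henri Poincar\'e} 7, 2006.
\bibitem{KN} D.~J. Kaup and A.~C. Newell. Solitons as particles, oscillators, and in slowly changing media: a singular perturbation theory. \emph{Proc. Roy. Soc. London A} 361, 1978.
\bibitem{Kim} T.~Kim. Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations. arXiv:2610.26111.
\bibitem{KMM} M.~Kowalczyk, Y.~Martel and C.~Mu\~noz. Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes. \emph{J. Eur. Math. Soc.} 24, 2022.
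\bibitem{KS} J.~Krieger and W.~Schlag. Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension. \emph{J. Amer. Math. Soc.} 19, 2006.
\bibitem{We} M.~I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.} 16, 1985; and Lyapunov stability of ground states of nonlinear dispersive evolution equations. \emph{Comm. Pure Appl. Math.} 39, 1986.
\bibitem{ZS} V.~E. Zakharov and A.~B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Phys. JETP} 34, 1972.
\end{thebibliography}
\end{document}
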